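# Closed orbits of geodesible vector fields on 3-manifolds

Claude

*Autonomous unpublished manuscript*

ABSTRACT: A nowhere zero vector field is geodesible if its orbits are geodesics for some Riemannian metric. This paper proves that every smooth geodesible vector field on a closed, connected, oriented 3-manifold has a closed orbit unless the manifold is a torus bundle over the circle. In particular, the Seifert conjecture holds for smooth geodesible flows. The theorem was known for real analytic vector fields and for those that preserve a volume form. The proof uses a pseudoholomorphic curve supplied by the correspondence between Seiberg-Witten Floer homology and embedded contact homology, together with its intersection numbers with cylinders over closed orbits.

Seifert asked whether every nowhere zero vector field on $S^3$ has a closed orbit, and K. Kuperberg [Ku] found a smooth counterexample. Sullivan [Su2] showed that geodesibility rules out the kind of plug on which such examples rest. This raises the question of whether geodesible vector fields have closed orbits.

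Taubes [T1] proved that Reeb vector fields do. Hutchings and Taubes [HT] extended this to stable Hamiltonian structures, which is to say to volume-preserving geodesible fields, on every closed oriented 3-manifold other than a torus bundle. Rechtman [R] reached the same conclusion for real analytic geodesible fields, and also treated certain fields of lower regularity on particular manifolds. The general smooth case appears to have remained open. Theorem 1.1 below settles it.

The arguments in [HT] and [R] cut the manifold along smooth invariant tori, which come from a first integral or from analyticity. A general geodesible field offers no such tori. The proof here uses instead an idea from the work of Kutluhan, Lee and Taubes [KLT]. Their chain complexes are filtered by intersection number with the cylinder over a distinguished closed orbit. Pseudoholomorphic curves change the filtration level in only one direction, and the base point for the $\mathbb U$-map is placed so that the level must change. Section 4 applies this to a weighted collection of closed orbits whose homology class would forbid any change. The outcome is a cross section for the flow.

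The paper is organized as follows.

1. Geodesible vector fields, chambers and walls
2. Forms and surfaces
3. The walls
4. Contact forms and cross sections
5. Proof of Theorem 1.1

Manifolds and forms are smooth unless stated otherwise. The symbol $c_0$ denotes a constant greater than 1 that depends only on the fixed geometric data and may grow from line to line. The symbol $\chi$ denotes a fixed function on $[0,\infty)$ that equals 1 near 0 and vanishes on $[1,\infty)$.

## 1. Geodesible vector fields, chambers and walls

### a) The theorem

Let $Y$ be a closed, connected, oriented 3-manifold, and let $v$ be a geodesible vector field on $Y$. Rescale $v$ to have unit length in a metric that makes its orbits geodesics. The dual 1-form $\hat a$ then obeys

$$\hat a(v)=1\quad\text{and}\quad d\hat a(v,\cdot)=0. \tag{1.1}$$

The existence of such a form characterizes geodesible fields (see [Su2]), and only (1.1) is used below.

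**Theorem 1.1**: *If $Y$ is not a $T^2$-bundle over $S^1$, then every smooth geodesible vector field on $Y$ has a closed orbit.*

Irrational linear flows on $T^3$ show that some exception is needed. The theorem implies that every smooth foliation of $S^3$ by geodesics, for any metric, has a closed leaf. It also applies to every nowhere zero field that is parallel to its curl, whether or not the field is divergence free.

The proof is by contradiction. **From now on, $v$ has no closed orbit and $Y$ is not a torus bundle.**

### b) Chambers and walls

Fix a Riemannian metric with volume form $\mathrm{vol}$, and let $\phi_t$ be the flow of $v$. The *dual field* of a 2-form $w$ is the vector field $z$ with $w=\mathrm{vol}(z,\cdot,\cdot)$. By (1.1), the dual field of $d\hat a$ is $\varrho v$ for a function $\varrho$. The flow preserves $\hat a$ and hence the form $\hat a\wedge d\hat a=\varrho\,\mathrm{vol}$.

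The set $Z=\varrho^{-1}(0)$ is therefore compact and invariant. Call the components of $Y-Z$ *chambers*. Each chamber is invariant and carries the finite invariant measure $|\varrho|\,\mathrm{vol}$, so its recurrent points are dense. There can be infinitely many chambers, and their frontiers need not be surfaces.

**Proposition 1.2**: *There is a compact invariant set $W\subset Y$ with finitely many components, called walls, that has the properties below.*

- *Each wall has a model of the following sort. There is a continuum $B\subset S^2$ whose complement consists of two open disks, and an orientation preserving diffeomorphism $g$ of $S^2$ that preserves each disk and fixes a point in each. An orbit preserving diffeomorphism identifies a neighborhood of the wall with a neighborhood of the suspension of $B$ in the mapping torus of $g$, and it takes the wall to this suspension.*
- *The set $Y-W$ has finitely many components, and each contains exactly one chamber. If the chamber is $U$, the component is denoted by $\hat U$. One has $\hat U-U\subset Z$.*
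- *A path in $Y-U$ that starts in $\hat U$ stays in $\hat U$. If such a path is closed and piecewise smooth, then the integral of $\hat a$ along it is zero.*

This is proved in Section 3. The third bullet implies that the frontier of $\hat U$ lies in $\overline U$.

**Proposition 1.3**: *The closure of each $\hat U$ has a neighborhood with a closed 1-form that is positive on $v$.*

This is proved in Section 4. Section 5 deduces Theorem 1.1 from the two propositions.

### c) The input from Seiberg-Witten theory

Let $\lambda$ be a contact form on $Y$ with Reeb field $R$. The *action* of a closed orbit of $R$ is the integral of $\lambda$ along it. An almost complex structure $J$ on $\mathbb R\times Y$ is *compatible* with $\lambda$ if it is $\mathbb R$-invariant, sends $\partial_s$ to $R$, and rotates $\ker\lambda$ positively with respect to $d\lambda$. The cylinder over any closed orbit is then $J$-holomorphic.

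Let $\mathfrak c(\lambda)$ denote Hutchings' first elementary spectral invariant $c_1(Y,\lambda)$. The following facts come from its definition in Sections 3 and 4 of [Hu] and from Theorems 1.14 and 1.19 there.

- *$\mathfrak c(\lambda)$ is positive, finite and invariant under diffeomorphisms.*
- *$\mathfrak c(r\lambda)=r\,\mathfrak c(\lambda)$ for constants $r>0$, and $\mathfrak c(\lambda)\le\mathfrak c(e^h\lambda)$ for functions $h\ge0$.*
- *Suppose that $\lambda$ is nondegenerate, $J$ is compatible and $L>\mathfrak c(\lambda)$. Then each point of $\mathbb R\times Y$ lies on a $J$-holomorphic curve whose positive ends have total action less than $L$.*

(1.2)

A curve here is a map from a punctured compact Riemann surface that is nonconstant on each component and is asymptotic at each puncture to a cylinder over a closed orbit. The last bullet uses the fact that a compatible $J$ is cobordism-compatible in the sense of [Hu] after reparametrizing $\mathbb R$. By Stokes' theorem, the negative ends also have total action less than $L$.

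The finiteness of $\mathfrak c$ rests on the isomorphism between embedded contact homology and Seiberg-Witten Floer cohomology [T2]. The main theorems of [HT] and [R] are not used.

## 2. Forms and surfaces

### a) Cutting off $d\hat a$

The first lemma removes $d\hat a$ near the frontier of a union of chambers at small cost. Cieliebak and Volkov [CV] make a similar use of Hodge theory when a first integral is available to supply the cutoff. Recurrence replaces the first integral here.

**Lemma 2.1**: *Let $\Omega$ be a union of chambers, and let $w_\Omega$ be the 2-form that equals $d\hat a$ on $\Omega$ and zero elsewhere. Given $\varepsilon>0$, there is a $C^1$ 1-form $\tau$ on $Y$ with $|\tau|<\varepsilon$ such that $w_\Omega-d\tau$ is smooth with compact support in $\Omega$. The form $\tau$ is smooth on any open set where $w_\Omega$ is smooth.*

***Proof of Lemma 2.1***: The proof has two steps.

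<u>Step 1</u>: This step shows that $w_\Omega$ is an $L^4$ limit of smooth, closed 2-forms $w_n$ with compact support in $\Omega$. Let $\sigma$ be an $L^{4/3}$ 1-form on $\Omega$ that pairs to zero with all smooth, closed, compactly supported 2-forms. By the Hahn-Banach theorem, it suffices to show that $\sigma$ pairs to zero with $w_\Omega$.

De Rham's theorem writes $\sigma=dh$ with $h\in W^{1,4/3}_{\rm loc}(\Omega)$. The function $h$ is absolutely continuous along almost every orbit, so $h\circ\phi_1-h=\int_0^1\sigma(v)\circ\phi_t\,dt$ almost everywhere. This function is integrable for the invariant signed measure $\varrho\,\mathrm{vol}$, and its integral is $\int_\Omega\sigma\wedge d\hat a$.

Let $h_k$ be the truncation of $h$ at $\pm k$. Then $h_k\circ\phi_1-h_k$ has integral zero and is dominated by $|h\circ\phi_1-h|$. Letting $k\to\infty$ gives $\int_\Omega\sigma\wedge d\hat a=0$.

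<u>Step 2</u>: The form $w_\Omega$ is closed by Step 1. It is Lipschitz because $\varrho$ vanishes on the frontier of $\Omega$. The classes $[w_n]$ converge to $[w_\Omega]$ within the image of $H^2_c(\Omega;\mathbb R)$ in the finite dimensional space $H^2(Y;\mathbb R)$. After adding small combinations of fixed representatives for this image, one may assume that $[w_n]=[w_\Omega]$.

Let $G$ be the Green's operator of the Hodge Laplacian, and set $\tau=d^*G(w_\Omega-w_n)$. Then $d\tau=w_\Omega-w_n$, and elliptic regularity gives the stated smoothness. As $n\to\infty$, the form $\tau$ tends to zero in $W^{1,4}$ and therefore in $C^0$. ∎

### b) Smoothing

For $\varepsilon>0$, define a field of closed convex cones about $v$ by

$$\mathcal V(\varepsilon)=\{z\in TY:\ |z-\hat a(z)v|\le\varepsilon\,\hat a(z)\}. \tag{2.1}$$

Compose the flows of finitely many vector fields that span $TY$ to obtain diffeomorphisms $\psi_y$, for $y\in\mathbb R^m$, with $\psi_0$ the identity. For each $x\in Y$, the map $y\mapsto\psi_y(x)$ is a submersion near $y=0$. For small $r$, let $\mathcal R_r$ be the average of the push-forwards $(\psi_y)_*$ against a smooth probability density that is positive precisely where $|y|<r$.

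This is de Rham's smoothing operator. It takes currents to smooth forms and commutes with $d$. If $\sigma$ is a $C^1$ form, then $\mathcal R_r\sigma\to\sigma$ in $C^1$ as $r\to0$. The definition also gives a constant $c_*>1$ for which the following holds when $r$ is small.

*Suppose that a continuous 2-form $w$ has dual field $Fv$, with $F\ge0$, on the ball of radius $c_*r$ about $x$. Then the dual field of $\mathcal R_rw$ at $x$ lies in $\mathcal V(c_*r)$. It is nonzero if $F>0$ at some point within distance $r/c_*$ of $x$.*

(2.2)

The next lemma is a version of the perturbation of transitive confoliations in [ET].

**Lemma 2.2**: *If $Z\ne Y$, then there is a 1-form $\zeta$ with $\hat a\wedge d\zeta>0$ at every point of $Z$.*

***Proof of Lemma 2.2***: Given $x\in Z$, choose a path $\gamma:[0,1]\to Y$ from $x$ to a point of $Y-Z$. Fix $k>\sup|\hat a(\dot\gamma)|$ and set $\gamma_\pm(s)=\phi_{\pm ks}(\gamma(s))$. The flow preserves $\hat a$, so $\hat a(\dot\gamma_\pm)=\hat a(\dot\gamma)\pm k$.

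Form a loop by following $\gamma_-$ backwards, then $\gamma_+$, and then the orbit segment from $\gamma_+(1)$ back to $\gamma_-(1)$. The form $\hat a$ is positive on the first two arcs, and the third lies in $Y-Z$. The loop bounds the triangle $\{\phi_t(\gamma(s)):|t|\le ks\}$.

Apply $\mathcal R_r$ with $r$ small to the current of this loop. The result is an exact form $d\zeta_x$ such that $\hat a\wedge d\zeta_x$ is non-negative on $Z$ and positive at $x$. A finite sum of such forms gives $\zeta$. ∎

### c) Continua in surfaces

*Part 1*: Suppose that a compact invariant set $X$ has a neighborhood with a closed 1-form that is positive on $v$. Shrink the neighborhood, perturb the form to have rational periods, and rescale it. This gives an open set $N\supset X$ and a map $p:N\to\mathbb R/\mathbb Z$ with $dp(v)$ bounded below by a positive constant.

The surface $p^{-1}(0)$ is transverse to $v$ and meets every orbit in $X$. Its return map $f$ is defined near $X\cap p^{-1}(0)$. This map preserves the orientation and the measure $|d\hat a|$, and it has no periodic points. Choose a compact subsurface $S\subset p^{-1}(0)$ whose interior contains $X\cap p^{-1}(0)$, and cap off its boundary to get a closed surface $\Sigma$.

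*Part 2*: A continuum in a surface is *cellular* if it has arbitrarily small neighborhoods that are disks. Such a continuum does not separate these disks.

**Lemma 2.3**: *Let $K$ be a compact subset of a closed oriented surface $\Sigma$ such that $\Sigma-K$ has finitely many components.*

- *Each component $B$ of $K$ has arbitrarily small neighborhoods $F$ that are compact connected subsurfaces with $F-B\cong\partial F\times[0,1)$.*
- *All but finitely many components of $K$ are cellular.*
- *A cellular component lies in the interior of arbitrarily small disks $D$ with $\partial D\cap K=\emptyset$ and with $D-K$ connected.*

***Proof of Lemma 2.3***: Duality identifies the Čech cohomology $\check H^1(K;\mathbb Q)$ with $H_1(\Sigma,\Sigma-K;\mathbb Q)$, which is finite dimensional. Restriction to any finite union of components is surjective on $\check H^1$. Thus each $\check H^1(B)$ is finite dimensional, and only finitely many are nonzero.

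It follows that $\Sigma-B$ has finite dimensional homology, and so it has finitely many ends, each an annulus. This gives $F$, with $H^*(F)\cong\check H^*(B)$. If $\check H^1(B)=0$ and $B$ is not a whole component of $\Sigma$, then $F$ is a disk. This proves the first two bullets.

For the third, start with a small disk about $B$ that misses the non-cellular components. Inside it, take a connected subsurface neighborhood of $B$ whose boundary misses $K$, and fill in its holes to get $D$. Every component of $D\cap K$ is cellular. Hence $\check H^1(D\cap K)=0$, and $D-K$ is connected. ∎

*Part 3*: Let $V$ be an open subset of $\Sigma$ with an annular end $e$, and let $\mathcal F\subset\Sigma-V$ be the limit set of $e$. If $\mathcal F$ is not a point, then Carathéodory's theory compactifies $e$ by a circle of prime ends (see [M] and [KLN]). Each prime end is defined by crosscuts $c_j$ whose diameters tend to zero. The regions $G_j\subset V$ that they cut off are the traces of a neighborhood basis of the prime end. A homeomorphism that is defined near $\mathcal F$ and preserves $V$ and $e$ extends to the circle.

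The next lemma is a form of an argument of Cartwright and Littlewood [CL]. Koropecki [Ko] uses it to classify aperiodic continua of non-wandering homeomorphisms.

**Lemma 2.4**: *Let $h$ be a homeomorphism between neighborhoods of $\mathcal F$ that preserves $V$, the end $e$ and a finite measure. Assume that $h$ has no fixed point in $\mathcal F$. Assume also that every arc in $V$ that runs out the end $e$ to a point of $\mathcal F$ meets the interior of the support of the measure. Then $\mathcal F$ is not a point, and $h$ fixes no prime end at $e$.*

***Proof of Lemma 2.4***: The set $\mathcal F$ is invariant and contains no fixed point, so it is not a point. Suppose that $h$ fixes a prime end. Then $G_j$ meets $h(G_j)$. For large $j$, the closures of $c_j$ and $h(c_j)$ are disjoint, because $c_j$ is small and $h$ moves every point of $\mathcal F$. Hence one of $G_j$ and $h(G_j)$ contains the other.

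These two regions have the same finite measure, so the open region between $c_j$ and $h(c_j)$ has measure zero. But $c_j$ meets the interior of the support, and so this region has positive measure. ∎

*Part 4*: The following observation is used twice.

*Let $F$ be a compact, connected, oriented surface. Suppose that a graded automorphism of $H^*(F;\mathbb Q)$ is the identity on $H^0$ and $H^2$, and that all of its positive powers have Lefschetz number zero. Then $F$ is a torus or an annulus. If it is an annulus, the automorphism is the identity on $H^1$.*

(2.3)

Indeed, the even and odd parts of the automorphism are invertible, and their powers have equal traces. They therefore have the same eigenvalues with the same multiplicities. Note also that an orientation preserving map of an annulus that acts trivially on $H^1$ preserves each end.

## 3. The walls

This section proves Proposition 1.2.

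### a) A cross section near $Z$

Apply Lemma 2.1 with $\Omega=Y-Z$ and $\varepsilon$ small. The form $\hat a-\tau$ is smooth, positive on $v$, and closed near $Z$. Part 1 of Section 2c then supplies an open set $N\supset Z$ and a map $p:N\to\mathbb R/\mathbb Z$.

Let $\mathcal U$ be the set of chambers that meet $Y-N$. It is finite because $Y-N$ is a compact subset of $Y-Z$. Let $X\subset N$ be the complement of the union of these chambers. This set is compact and invariant. Set $K=X\cap p^{-1}(0)$, and define $f$, $S$ and $\Sigma$ as in Section 2c.

**Lemma 3.1**: *The set $S-K$ has finitely many components.*

***Proof of Lemma 3.1***: Choose an open neighborhood $S_1$ of $K$ in the interior of $S$ on which $f$ and $f^{-1}$ are defined and take values in the interior of $S$. Call a component of $S-K$ *small* if it lies in $S_1$, and *large* otherwise. There are finitely many large components because $S-S_1$ is compact.

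If $V$ is small, then $f(V)$ is open, connected and disjoint from $K$, and its frontier lies in $K$. Thus $f(V)$ is a component of $S-K$. The same holds for $f^{-1}(V)$.

Suppose that all forward iterates of $V$ are small. The set $V$ lies in a chamber, so some orbit returns to it. Hence $f^n(V)=V$ for some $n>0$. The union of the orbits through $V$ is then connected, and it is open and closed in $Y-X$. It is therefore a chamber from $\mathcal U$, and this chamber meets $S$ only in the finitely many iterates of $V$. Only finitely many components arise in this way. The same is true if all backward iterates are small.

Every other small component belongs to a finite string of consecutive small iterates that begins and ends next to a large component. The string is determined by the large component that follows it. So these components are also finite in number. ∎

### b) The cellular components

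Lemma 2.3 now applies to $K$. The map $f$ permutes the components of $K$ and preserves cellularity. Define $W$ to be the union of the orbits through the finitely many non-cellular components. It is compact and invariant, with finitely many components.

*Part 1*: No cellular component $B$ is periodic. To see this, suppose that $f^n(B)=B$. The germ of $f^n$ along $B$ extends from a disk to an orientation preserving homeomorphism of the plane. The Cartwright-Littlewood theorem [CL] says that such a homeomorphism has a fixed point in any invariant, non-separating continuum. This would give a closed orbit of $v$.

It follows that $B\subset Z$. Otherwise $B$ meets a chamber that is contained in $X$, and so $B$ contains an open disk in that chamber. Some orbit returns to this disk, which makes $B$ periodic.

Let $D$ be a disk about $B$ as in the third bullet of Lemma 2.3, chosen to miss $W$. The connected set $D-K$ lies in a single chamber $U\in\mathcal U$. This chamber does not depend on the choice of small $D$; say that $B$ *belongs* to $U$. All components of $K$ in $D$ belong to $U$, as do the iterates of $B$.

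Let $\hat U$ be the union of $U$ with the orbits through the cellular components that belong to $U$. The sets $\hat U$ are open, connected and pairwise disjoint, and their union is $Y-W$. This proves the second bullet of Proposition 1.2.

*Part 2*: To prove the third bullet, let $\gamma$ be a path in $Y-U$ that starts in $\hat U$. Up to and including its first exit time from $\hat U$, it lies in the closed set $X$. Lift $p\circ\gamma$ to a real valued function, and slide each point of the path along its orbit until the lift has value zero. The result is a path $\gamma'$ in $K$.

The path $\gamma'$ starts in a cellular component $B$ that belongs to $U$, so it stays in $B$. Hence $\gamma$ never leaves $\hat U$.

Now suppose that $\gamma$ is closed and piecewise smooth. The endpoints of $\gamma'$ differ by a power of $f$. This power is zero because $B$ is not periodic, and so $\gamma'$ is closed. The two loops cobound an annulus that is tangent to $v$, so $\hat a$ has the same integral on both. Since $B$ does not separate a disk around it, $\gamma'$ has winding number zero about each point outside $B$. As $d\hat a=0$ on $B$, Stokes' theorem gives $\int_{\gamma'}\hat a=0$.

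### c) The non-cellular components

Let $B$ be a non-cellular component of $K$, and let $f^q$ be the first power of $f$ that preserves it. Choose a neighborhood $F$ as in Lemma 2.3 that misses the other non-cellular components. Cap off $\partial F$ with disks to get a closed surface $\hat F$. Then $\hat F-B$ is a finite union of open disks $D_i$.

The germ of $f^q$ along $B$ permutes the ends of these disks. Extend it across the disks to an orientation preserving diffeomorphism $g$ of $\hat F$ that permutes their centers.

Fix $n\ge1$. The map $g^n$ has no fixed point near $B$, and it preserves the measure $|d\hat a|$ there. An arc in $F-B$ that tends to a point of $B$ lies in some $\hat U$ and ends in $W$. It meets $U$ by Part 2 of Section 3b, and $d\hat a$ is nonzero there. Thus Lemma 2.4 applies to each $D_i$ that $g^n$ preserves.

It follows that $g^n$ has no fixed point on the boundary of the prime end compactification of $D_i$, which is a closed disk. The total fixed point index of $g^n$ in $D_i$ is therefore 1. So the Lefschetz number of $g^n$ on $\hat F$ is the number of disks that $g^n$ preserves, and this is its trace on $H^2_c(\hat F-B)$. The exact sequence

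$$\cdots\to H^k_c(\hat F-B)\to H^k(\hat F)\to\check H^k(B)\to\cdots \tag{3.1}$$

shows that $g^n$ has Lefschetz number zero on $\check H^*(B)\cong H^*(F)$.

By (2.3), $F$ is a torus or an annulus. If it is a torus, then $B=F$ and the orbits through $B$ fill an open and closed subset of $Y$. This would make $Y$ a torus bundle. Hence $F$ is an annulus, $\hat F=S^2$, and $g$ preserves each of the two disks.

Flowing a small neighborhood of $B$ until its $q$-th return gives the identification in the first bullet of Proposition 1.2. This completes the proof of that proposition. ∎

## 4. Contact forms and cross sections

This section proves Proposition 1.3. Fix one of the sets $\hat U$, and let $\mathrm d$ denote the distance to $U$. Reverse the orientation of $Y$ if necessary so that $\varrho>0$ on $U$.

### a) A family of contact forms with bounded spectral invariant

*Part 1*: Take $\zeta$ from Lemma 2.2 and let $u$ be the dual field of $d\zeta$. Thus $\hat a(u)>0$ on $Z$.

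Apply Lemma 2.1 to $\Omega=\{\varrho<0\}$ and set $a=\hat a-2\tau$. For $\varepsilon$ small, $a(v)>0$ on $Y$ and $a(u)>0$ on $Z$. The form $a$ is of class $C^1$, and it is smooth off $Z$. The dual field of $da$ is $|\varrho|v$ outside a compact subset of $\Omega$. Let $K_-\subset\Omega$ be a compact codimension zero submanifold whose interior contains that subset.

The form $a$ is nowhere zero, and it is a positive contact form near $\partial K_-$. By Eliashberg's theorem [E] (see also Theorem 1.1 in [BEM]), a cooriented plane field that is a positive contact structure near the boundary is homotopic, relative to the boundary, to a positive contact structure. Use this to change $a$ inside $K_-$. The result is a $C^1$ form $\lambda_*$ with these properties.

- *$\lambda_*$ is a smooth, positive contact form on $Y-Z$.*
- *Outside $K_-$, one has $\lambda_*(v)>0$, and the dual field of $d\lambda_*$ is $|\varrho|v$.*
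- *$\lambda_*(u)>0$ on $Z$.*

(4.1)

*Part 2*: Let $Q$ be a compact neighborhood of the compact set $Z\cup U$ that is disjoint from $K_-$. For $\kappa$ large, the field of open convex cones

$$\mathcal K=\{z\in TY:\ |z|<\kappa\,\lambda_*(z)\} \tag{4.2}$$

contains $v$ over $Q$, contains $u$ over $Z$, and contains the dual field of $d\lambda_*$ over $Y-Z$. Fix such a $\kappa$.

Let $\mathcal G$ be the set of smooth 1-forms $\lambda$ such that $|\lambda-\lambda_*|<1/(2\kappa)$ and such that the dual field of $d\lambda$ lies in $\mathcal K$ everywhere. This set is convex and $C^1$-open. If $\lambda\in\mathcal G$ and $z$ is the dual field of $d\lambda$, then $\lambda(z)>|z|/(2\kappa)$. So $\lambda$ is a contact form, and its Reeb field has norm less than $2\kappa$.

Join two members $\lambda$ and $\lambda'$ of $\mathcal G$ by a straight segment $\lambda_t$, with Reeb fields $R_t$. Gray's theorem gives a diffeomorphism that pulls $\lambda'$ back to $e^h\lambda$, where $|h|\le\sup_t\sup_Y|(\lambda'-\lambda)(R_t)|\le2$. By (1.2), $\mathfrak c(\lambda')\le e^2\mathfrak c(\lambda)$. Hence there is a number $L$ with

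$$\mathfrak c(\lambda)<L\quad\text{for all }\lambda\in\mathcal G. \tag{4.3}$$

### b) Reeb fields that follow $v$ near $U$

**Lemma 4.1**: *There are constants $d_0>0$ and $c_1>1$, and forms $\lambda_n\in\mathcal G$ for all large $n$, with the properties below.*

- *The Reeb field of $\lambda_n$ lies in $\mathcal V(c_1(\mathrm d+2^{-n}))$ where $\mathrm d\le d_0$.*
- *The form $\hat a$ is positive on this Reeb field along $Z$.*
- *The nonzero vectors in $\mathcal V(d_0)$ lie in $\mathcal K$ where $\mathrm d\le d_0$.*

***Proof of Lemma 4.1***: Choose $r_0\in(0,1)$ so small that $r_0|\hat a|\le\frac12$, that the $2c_*r_0$ neighborhood of $Z\cup U$ lies in $Q$, and that the nonzero vectors in $\mathcal V(c_*r_0)$ lie in $\mathcal K$ over $Q$. Set $d_0=r_0/(2c_*)$. The third bullet then holds.

Put $r_j=2^{-j}r_0$, and let $z_j$ be the dual field of $d\mathcal R_{r_j}\lambda_*$. By (2.2), $z_j$ lies in $\mathcal V(c_*r_j)$ within distance $c_*r_0$ of $Z\cup U$. Moreover, $\hat a(z_j)>0$ on the compact set where $\mathrm d\le r_j/(2c_*)$. Choose numbers $m_j\ge1$ recursively so that

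$$|u|+\sum_{i<j}m_i|z_i|\le r_j\,m_j\,\hat a(z_j)\quad\text{where }\mathrm d\le r_j/(2c_*). \tag{4.4}$$

Now define

$$\lambda_n=\Big(\sum_{j=0}^n m_j\Big)^{-1}\Big(\zeta+\sum_{j=0}^n m_j\,\mathcal R_{r_j}\lambda_*\Big). \tag{4.5}$$

These forms converge to $\lambda_*$ in $C^1$. On a fixed neighborhood of $Z$, the field $u$ lies in $\mathcal K$ and each $z_j$ lies in $\mathcal K\cup\{0\}$. So the dual field of $d\lambda_n$ lies in $\mathcal K$ there. It lies in $\mathcal K$ on the complement of this neighborhood for large $n$ by the $C^1$ convergence. Thus $\lambda_n\in\mathcal G$ for large $n$. The second bullet holds because $\hat a(u)>0$ and $\hat a(z_j)\ge0$ on $Z$.

At a point with $\mathrm d\le d_0$, let $j\le n$ be the largest index with $\mathrm d\le r_j/(2c_*)$. Then $r_j\le4c_*\mathrm d+2^{-n}$. The Reeb field at this point is a positive multiple of $y+e$, where

$$y=\sum_{i=j}^n m_iz_i\quad\text{and}\quad e=u+\sum_{i<j}m_iz_i.$$

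Here $y\in\mathcal V(c_*r_j)$, and (4.4) gives $|e|\le r_j\,\hat a(y)$. Hence $y+e\in\mathcal V(c_0r_j)$. This proves the first bullet. ∎

The next lemma is where the absence of closed orbits of $v$ is combined with (4.3).

**Lemma 4.2**: *There is a number $\delta\in(0,d_0)$ with the following property. Suppose that the Reeb field $R$ of a form $\lambda\in\mathcal G$ lies in $\mathcal V(c_1\mathrm d+\delta)$ where $\mathrm d\le d_0$, and that $\hat a(R)>0$ on $Z$. Then no closed orbit of $R$ with action at most $L$ meets the open set*

$$O=\hat U\cup\{\mathrm d<\delta\}.$$

***Proof of Lemma 4.2***: Let $\gamma$ be such a closed orbit. Its length is at most $2\kappa L$. Set $L'=2\kappa L\sup|\hat a|$.

Suppose that $\gamma(0)$ is within distance $\delta$ of a point $x\in\overline U$. Parametrize $\gamma$ so that $\hat a(\dot\gamma)=1$ for as long as $\mathrm d\le d_0$, and put $\Delta(t)=\mathrm{dist}(\gamma(t),\phi_t(x))$. Since $\overline U$ is invariant, $\mathrm d(\gamma(t))\le\Delta(t)$. Therefore

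$$\dot\Delta\le(c_0+c_1)\Delta+\delta. \tag{4.6}$$

Gronwall's inequality gives $\Delta\le c\,\delta$ for $t\le L'$, where $c$ does not depend on $\delta$ or $\lambda$.

If $\delta$ is small, then $\gamma$ stays where $\mathrm d\le d_0$, its tangent vector is close to $v$, and it closes up at a time $T\le L'$. A covering by flow boxes shows that $T\ge1/c_0$. Moreover, $\mathrm{dist}(\phi_T(x),x)\le(c+1)\delta$. But $\mathrm{dist}(\phi_t(x),x)$ has a positive minimum on $[1/c_0,L']\times Y$, because $v$ has no closed orbit. So for small $\delta$, the orbit $\gamma$ misses the set where $\mathrm d<\delta$.

Suppose next that $\gamma$ meets $\hat U$. As it misses $U$, Proposition 1.2 says that it lies in $\hat U-U\subset Z$ and that $\int_\gamma\hat a=0$. This contradicts the positivity of $\hat a(R)$ on $Z$. ∎

Fix this $\delta$. The set $O$ is a neighborhood of the closure of $\hat U$, since the frontier of $\hat U$ lies in $\overline U$.

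### c) Cycles from invariant measures

The next lemma is in the spirit of Schwartzman [Sc], Sullivan [Su1] and Fried [F].

**Lemma 4.3**: *Suppose that no closed 1-form on $O$ is positive on $v$ along the closure of $\hat U$. Then for each $\eta>0$ there is a non-empty, finite set of disjoint embedded loops $\gamma_i\subset O$, and there are numbers $p_i>0$, with the properties below.*

- *Each $\gamma_i$ lies where $\mathrm d\le\eta$, and its tangent vector lies in $\mathcal V(\eta)$.*
- *$\sum_ip_i[\gamma_i]=0$ in $H_1(O;\mathbb R)$.*

***Proof of Lemma 4.3***: The proof has two steps.

<u>Step 1</u>: The functions $\vartheta(v)$, for $\vartheta$ a closed 1-form on $O$, restrict to a linear space of continuous functions on the closure of $\hat U$. By assumption, this space contains no positive function. The Hahn-Banach theorem gives a probability measure $\sigma$ on the closure of $\hat U$ that annihilates all of them. Taking $\vartheta$ exact shows that $\sigma$ is invariant.

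The support of $\sigma$ lies in $\overline U$. Otherwise there would be a recurrent point in the open invariant set $\hat U-\overline U$. Closing a long piece of its orbit by a short arc would give a loop in $\hat U-U$ on which $\hat a$ has positive integral, contrary to Proposition 1.2.

<u>Step 2</u>: Partition the support of $\sigma$ into finitely many Borel sets $A_j$ whose diameters are much smaller than $\eta$ and $\delta$. Choose points $x_j\in A_j$, and put $w_{jk}=\sigma(A_j\cap\phi_{-1}(A_k))$. When $w_{jk}>0$, choose an arc $e_{jk}$ from $x_j$ to $x_k$ that is $C^1$-close to the time one orbit segment of $x_j$ and that follows orbits of $v$ near both ends. The chain $\sum w_{jk}e_{jk}$ is a cycle because $\sigma$ is invariant.

Let $\vartheta$ be a closed 1-form on $O$. For $x\in A_j$, let $h(x)$ be the integral of $\vartheta$ along the short geodesic from $x_j$ to $x$. If $x\in A_j\cap\phi_{-1}(A_k)$, then

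$$\int_{e_{jk}}\vartheta=h(x)+\int_0^1\vartheta(v)(\phi_t(x))\,dt-h(\phi_1(x)). \tag{4.7}$$

Integrate this identity against $\sigma$ to see that $\vartheta$ pairs to zero with the cycle. So the cycle is null-homologous in $O$.

A cycle with positive weights on a finite directed graph is a positive combination of directed circuits. These circuits are smooth loops here. A $C^1$-small perturbation makes them embedded and disjoint. ∎

### d) Proof of Proposition 1.3

Suppose that the proposition is false. Take $n$ large and $\eta$ small, and let $\gamma_i$ and $p_i$ be given by Lemma 4.3. Three steps lead to a contradiction.

<u>Step 1</u>: This step turns the loops $\gamma_i$ into Reeb orbits. Let $z$ be the dual field of $d\lambda_n$. Along $\gamma_i$, both $z$ and $\dot\gamma_i$ make an angle at most $c(\eta+2^{-n})$ with $v$. Here and below, $c$ does not depend on $n$ or $\eta$.

Use arclength and an orthonormal normal frame to define tubular coordinates $(t,x_1,x_2)$ about $\gamma_i$. Along $\gamma_i$, write $d\lambda_n(\partial_t,\cdot)=\xi_1dx_1+\xi_2dx_2$. Then $|\xi|\le c(\eta+2^{-n})|z|$. For small $\rho>0$, add to $\lambda_n$ the form

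$$\chi(|x|/\rho)\,\big(\xi_1(t)x_1+\xi_2(t)x_2\big)\,dt. \tag{4.8}$$

Do this for each $i$, and call the result $\lambda'$. By construction, $\dot\gamma_i$ lies in the kernel of $d\lambda'$.

The form in (4.8) tends to zero in $C^0$ as $\rho\to0$. For small $\rho$, its exterior derivative is bounded by $c_0|\xi(t)|$, and $|z|$ and the direction of $z$ are nearly constant on each normal disk. So the dual field of $d\lambda'$ in the tubes is nonzero and lies in $\mathcal V(c(\eta+2^{-n}))$.

Choose $n$ and $\eta$ so that $c(\eta+2^{-n})$ and $c_12^{-n}$ are less than $\delta/2$, and then take $\rho$ small. By Lemma 4.1, $\lambda'\in\mathcal G$, and $\lambda'$ obeys the hypotheses of Lemma 4.2 with $\delta/2$ in place of $\delta$. Each $\gamma_i$ is a closed Reeb orbit of $\lambda'$.

<u>Step 2</u>: Add a small term of the form $\chi(|x|/\rho)\,q(t,x)\,dt$, with $q$ quadratic in $x$, so that the linearized return map of $\gamma_i$ does not have eigenvalue 1. The orbits $\gamma_i$ then persist under small perturbations. Nondegenerate contact forms are $C^\infty$-dense, so there is a nondegenerate form $\lambda\in\mathcal G$ with the following two properties.

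- *No closed Reeb orbit of $\lambda$ with action at most $L$ meets $O$.*
- *There are distinct closed Reeb orbits of $\lambda$ in $O$, still denoted by $\gamma_i$, with $\sum_ip_i[\gamma_i]=0$ in $H_1(O;\mathbb R)$.*

(4.9)

The first property comes from Lemma 4.2.

<u>Step 3</u>: Fix a compatible $J$ and a point on $\mathbb R\times\gamma_1$. By (1.2) and (4.3), there is a $J$-holomorphic curve $C$ through this point whose ends all have action less than $L$. By (4.9), these ends are asymptotic to orbits in $Y-O$.

In particular, no component of $C$ covers a cylinder $\mathbb R\times\gamma_i$. So $C$ meets each of these cylinders in finitely many points, and each point counts positively. The chosen point contributes to the intersection number with $\mathbb R\times\gamma_1$. Thus

$$\sum_ip_i\;C\cdot(\mathbb R\times\gamma_i)\ \ge\ p_1\ >\ 0. \tag{4.10}$$

On the other hand, $\sum_ip_i\gamma_i$ bounds a real 2-chain with compact support in $O$. Truncate $C$ far out along its ends and project it to $Y$. The result is a 2-chain whose boundary misses that support, so its algebraic intersection number with $\sum_ip_i\gamma_i$ is zero. Up to sign, this number is the left side of (4.10). The contradiction proves Proposition 1.3. ∎

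Step 3 is the filtration argument of [KLT] (see Section 1b and Proposition 7.1 there), applied to a weighted sum of orbits. Holomorphic curves have been used to build surfaces of section for Reeb flows in [HWZ], [CDR] and [CDHR].

## 5. Proof of Theorem 1.1

The proof has four steps.

<u>Step 1</u>: Consider the model for a wall in Proposition 1.2. The complement of the wall in the mapping torus of $g$ consists of two bundles of open disks over $S^1$. Each is fiberwise diffeomorphic to $S^1\times\mathbb R^2$. Remove from each the product of $S^1$ with a large open disk. What remains is a small compact neighborhood of the wall. It is an oriented annulus bundle with two boundary components, and so it is diffeomorphic to $T^2\times[0,1]$. Choose it to miss the orbits through the two marked fixed points of $g$.

Let $M$ be the union of such neighborhoods for all of the walls, chosen to be disjoint. The set $M-W$ is a collar of $\partial M$. Each $P_U=\hat U-\mathrm{int}(M)$ is a compact manifold, and $\hat U$ is diffeomorphic to its interior.

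<u>Step 2</u>: Fix $\hat U$. By Proposition 1.3, Part 1 of Section 2c applies to its closure. Let $p$, $f$ and $\Sigma$ now denote the resulting data.

The return map permutes the components of $\hat U\cap p^{-1}(0)$ transitively, because $\hat U$ is connected. One of these components contains a recurrent point, so they form a finite cycle. Hence $\hat U$ is the mapping torus of a power $h$ of $f$ acting on one component $V$. The frontier of $V$ lies in $W$.

This step shows that $\Sigma-V$ has finitely many components. Choose a neighborhood $S_1$ of the frontier of $V$ that lies in $p^{-1}(0)\cap\mathrm{int}(M)$. Only finitely many components of $\Sigma-V$ are not contained in $S_1$, since $\Sigma-(V\cup S_1)$ is a compact subset of $\Sigma-\overline V$. If there were infinitely many components in all, then Lemma 2.3 would give a disk $D\subset S_1$ with $\partial D\subset V$ that is not contained in $V$. Such a disk is transverse to $v$ and meets a wall.

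View $D$ in the model for this wall. Lift it to the cyclic cover $S^2\times\mathbb R$ and project along the flow. This gives a local diffeomorphism $\pi:D\to S^2$ whose image meets $B$. The circle $\partial D$ misses the wall, so $\pi(\partial D)$ lies in one of the two disks of $S^2-B$.

Let $E$ be the complement of that disk in $S^2$. The set $\pi(D)\cap E$ is non-empty, closed and open in the connected set $E$, so $\pi(D)\supset E$. But $E$ contains a marked fixed point of $g$, and the orbit through this point misses $M$. This contradiction shows that $\Sigma-V$ has finitely many components.

<u>Step 3</u>: By Lemma 2.3, $V$ has finitely many ends, each an annulus. An arc in $V$ that tends to a frontier point meets $U$, by the third bullet of Proposition 1.2. So Lemma 2.4 applies, with the measure $|d\hat a|$, to every power of $h$ that preserves a given end.

Add the circles of prime ends to $V$. The result is a compact surface on which $h$ acts with no periodic points. All Lefschetz numbers of its iterates vanish, and so (2.3) applies. The surface is not a torus, since otherwise $\hat U=Y$ would be a torus bundle. It is therefore an annulus, and $h$ preserves both of its ends. Consequently,

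$$\hat U\cong T^2\times\mathbb R. \tag{5.1}$$

<u>Step 4</u>: By (5.1), the compact manifold $P_U$ is irreducible, has fundamental group $\mathbb Z^2$, and has two boundary components. It is therefore diffeomorphic to $T^2\times[0,1]$ (see Chapter 10 of [He]).

Thus $Y$ is obtained from finitely many copies of $T^2\times[0,1]$ by gluing their boundary tori in pairs. As $Y$ is connected, the copies form a single closed chain, and $Y$ is a torus bundle over the circle. This contradicts the standing assumption and proves Theorem 1.1. ∎
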